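# Perverse sheaves of Lagrangian fibrations as direct images of differential forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schnell related the perverse sheaves of a Lagrangian fibration to the direct images of holomorphic forms, after passing to associated graded objects on both sides. We remove both associated gradeds by deforming the total space. We extend his theorem to arbitrary symplectic singularities and singular bases. As an application, we prove that every Lagrangian fibration of a Kähler manifold over a smooth base has a multiplicative decomposition theorem.

## 1. Introduction

In the *smooth setting*, $M$ is a connected Kähler manifold of dimension $2n$, not necessarily compact, with Kähler form $\omega$ and closed holomorphic symplectic form $\sigma$. The holomorphic map $f:M\to B$ is proper and surjective with connected fibres, $B$ is a complex manifold of dimension $n$, and the smooth fibres are Lagrangian. Write
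$$Rf_*\mathbb Q_M(n)[2n]\cong\bigoplus_{i=-n}^nP_i[-i],\qquad G_{i,k}=\operatorname{gr}^F_{-k}\operatorname{DR}(\mathcal P_i)[-i],$$
where $(\mathcal P_i,F)$ is the filtered right $\mathcal D$-module underlying $P_i$. Let $E_B=\bigoplus_j\Omega^j_B[-j]$, with zero differential.

### What was known

**The symmetry.** Schnell's main theorem [S] is an isomorphism $\bigoplus_iG_{i,k}\cong\bigoplus_iG_{k,i}$ in the derived category of graded $E_B$-modules. It implies a conjecture of Shen–Yin [SY2]. Up to shift, the left side is the associated graded of $Rf_*\Omega_M^{n+k}$ for the perverse filtration, and the right side is that of $\operatorname{DR}(\mathcal P_k)$ for the Hodge filtration. Schnell asks whether the two objects can be related without taking associated gradeds [S, end of Section 8]. Maulik–Shen–Yin [MSY1] conjectured that $\mathcal P_k$ quantizes a formal Fourier–Mukai transform of $\Omega^{n+k}_M$. They proved this for smooth fibrations and certain surfaces.

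**Singular varieties.** Xin [X] proved $G_{i,k}\cong G_{k,i}$ for intersection complexes when the variety has a symplectic resolution and the base is smooth. The numerical symmetry for compact irreducible symplectic varieties was known when there is a symplectic resolution [FSY] or the singularities are isolated [T].

**Cup products.** Maulik–Shen–Yin conjectured that every Lagrangian fibration has a multiplicative decomposition theorem [MSY3, Conjecture 3.11(a)]. The general case is still stated as a conjecture in [DQ], which works with dualizable abelian fibrations. A multiplicative splitting of global cohomology is known for projective irreducible symplectic manifolds [SY1]. The weaker sheaf-theoretic statement that the perverse *truncations* are multiplicative is known for dualizable abelian fibrations satisfying Fourier vanishing [MSY2], and for Ngô fibrations with rationally smooth total space [WWY].

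### What is new

**Theorem A.** *In the smooth setting there is a formal deformation $M_t$ of the complex manifold $M$ over $\mathbb C[[t]]$ such that, for every $k$,*
$$Rf_*\Omega^{n+k}_{M_t}[n]\;\cong\;\prod_pF_p\operatorname{DR}(\mathcal P_k)\,t^p$$
*in the derived category of sheaves of $\mathbb C[[t]]$-modules on $B$. This comes from an isomorphism (4.2) of modules over the completed Rees ring of $\mathcal D_B$. In particular,*
$$Rf_*\Omega^{n+k}_{M_t}[n]\otimes_{\mathbb C[[t]]}\mathbb C((t))\;\cong\;P_k\otimes_{\mathbb Q}\mathbb C((t)).$$

Here $\Omega^p_{M_t}$ is the sheaf of relative forms, and $f$ is regarded only as a continuous map. Theorem A answers Schnell's question.

In the *singular setting*, $X$ is a quasi-projective symplectic variety of dimension $2n$. That is, $X$ is normal and $X_{\rm reg}$ carries a symplectic form $\sigma$ that extends to resolutions. The map $f:X\to Y$ is a projective morphism to a smooth variety, $\dim f(X)=n$, and $\sigma$ vanishes on the general fibre. Singular bases are covered by embedding them in $Y$. We define $P_i$ and $G_{i,k}$ using $\mathrm{IC}_X(n)$, and put $I\Omega_X^p=\operatorname{gr}^F_{-p}\operatorname{DR}(\mathrm{IC}_X)[p-2n]$. All sheaves are analytic.

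**Theorem B.** *In the singular setting, and in the smooth setting with $(X,Y)=(M,B)$, there are isomorphisms in the derived category of dg $E_Y$-modules*

(a) $\bigoplus_iG_{i,k}\cong\bigoplus_iG_{k,i}$, *respecting the grading by $i$;*

(b) $Rf_*I\Omega_X^{n+k}[n]\cong\operatorname{gr}^F\operatorname{DR}(\mathcal P_k)$.

*A one-form $\beta$ acts on the right by contraction, and on the left through the $(0,1)$-form $\theta(\beta)$ defined below.*

Part (a) in the smooth setting is Schnell's theorem. Part (b), as a statement about modules, is new even there.

**Theorem C.** *In the smooth setting there is a decomposition $Rf_*\mathbb Q_M\cong\bigoplus_{p=0}^{2n}K_p$, with $K_p\cong P_{p-n}[-n-p]$, such that cup product maps $K_p\otimes K_q$ into $K_{p+q}$.*

This proves the sheaf-theoretic conjecture of Maulik–Shen–Yin, with no hypothesis on the singular fibres. We make no claim about motivic refinements.

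The operators in Section 2, their Weil elements and the use of Koszul duality come from [S]. Other borrowed ideas are credited where they occur.

## 2. Operators and Koszul complexes

Brackets are supercommutators, and tensor products follow the Koszul sign rule. Let $Y$ be a complex manifold of dimension $d$ with local coordinates $y_a$. A *small* open set is a Stein open subset of a chart. Sections of graded sheaves are taken one graded piece at a time. Let $\xi_a$ and $c_a$ be the local generators of $S=\operatorname{Sym}T_Y$ and $\bigwedge T_Y$. A dot denotes summation over $a$.

Suppose one-forms act on a complex $(A,\delta)$ by odd operators $u_a=u(dy_a)$ that anticommute with each other and with $\delta$. Put
$$L_uA=(A\otimes S,\ \delta+u\cdot\xi),\qquad \widehat L_uA=\Big(\prod_mA\otimes S^m,\ \delta+u\cdot\xi\Big).$$
For a complex $L$ of $S$-modules, put $\operatorname{Kos}L=(L\otimes\bigwedge T_Y,\ d_L-\xi\cdot\partial_c)$, with $\deg c_a=-1$. The form $dy_a$ acts on it by $\partial/\partial c_a$. This functor preserves quasi-isomorphisms, and $\operatorname{Kos}(\operatorname{gr}^F\mathcal P)\cong\operatorname{gr}^F\operatorname{DR}(\mathcal P)$.

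If $A$ is bounded and $u$ has degree one, setting $\xi=c=0$ gives a quasi-isomorphism $\operatorname{Kos}L_uA\to A$. It has the $E_Y$-linear section
$$A\longrightarrow\operatorname{Kos}L_uA,\qquad \alpha\mapsto\exp(c\cdot u)\alpha.\tag{2.1}$$
The same holds for $\widehat L_u$.

**Definition.** A *package* on $Y$ is a bounded complex $(A,\delta)=\bigoplus_{k=-n}^nA_k$ of fine $\mathcal O_Y$-modules with coherent cohomology, together with the following $\mathcal O_Y$-linear operators. We write $(j,k)$ for (degree, weight).

- Operators $e(\beta),v(\beta),\theta(\beta)$, linear in $\beta\in\Omega^1_Y$, of bidegrees $(1,1),(-1,-1),(1,0)$.
- An operator $\omega$ of bidegree $(2,1)$.
- An automorphism $w$ sending bidegree $(j,k)$ to $(j-2k,-k)$.

We require three properties.

**(P1)** All these operators supercommute with $\delta$. Any two operators of type $e,v,\theta$ anticommute, and
$$[\omega,e]=[\omega,\theta]=0,\quad[\omega,v]=\theta,\quad wew^{-1}=v,\quad wvw^{-1}=-e,\quad w\theta w^{-1}=\theta.$$

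**(P2)** Give $\xi$ weight $-1$, and put $N_i=\mathcal H^i(L_eA)$. Then $L_eA\cong\bigoplus N_i[-i]$ in the derived category of graded $S$-modules. The $N_i$ are coherent with support of codimension at least $d$, and $\omega^i:N_{-i}\to N_i$ is bijective for $i\ge0$.

**(P3)** Locally, $A_k$ is quasi-isomorphic to a complex of finite free modules in degrees $[k-d,k]$.

### Induced $\mathcal D$-modules

We recall a construction from [Sa2]. For an $\mathcal O_B$-module $\mathcal F$, the sheaf $\widetilde{\mathcal F}=\mathcal F\otimes\mathcal D_B$ embeds in $\mathcal Hom_{\mathbb C}(\mathcal O_B,\mathcal F)$. A first-order operator $\nabla$ satisfying
$$\nabla(g\alpha)=g\nabla\alpha+\sum_a(\partial g/\partial y_a)\,u_a\alpha$$
acts on it by composition. Locally it acts as $\nabla+u\cdot\partial_y$ on $\mathcal F[\partial_y]$. A complex $\mathcal F$ with such differentials thus gives a complex $\widetilde{\mathcal F}$ of right $\mathcal D_B$-modules, with a natural quasi-isomorphism $\operatorname{DR}(\widetilde{\mathcal F})\to\mathcal F$.

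### The package in the smooth setting

Let $\mathcal A^{p,q}$ be the sheaf of smooth $(p,q)$-forms on $M$. Place $f_*\mathcal A^{n+k,q}$ in weight $k$ and degree $k+q-n$, and take $\delta=\bar\partial$. Thus $A_k\simeq Rf_*\Omega_M^{n+k}[n-k]$.

Let $e(\beta)$ be wedge product with $f^*\beta$. Let $v(\beta)$ be contraction with the vector field whose contraction with $\sigma$ is $f^*\beta$. These vector fields are vertical, so $[v,e]=0$. Let $\omega$ act by wedge product. Then $\theta(\beta)=[\omega,v(\beta)]$ is wedge product with the $\bar\partial$-closed $(0,1)$-form $-v(\beta)\omega$, which we also denote by $\theta(\beta)$.

Wedge product with $\sigma$ and the weight grading extend to an $\mathfrak{sl}_2$-action. Let $w$ be its Weil element. Since $[\sigma,v]=-e$ and $[\sigma,e]=[\sigma,\theta]=0$, (P1) holds.

Let $\mathcal C$ be the complex induced from $(A,\partial+\bar\partial)$, with filtration $F_p\mathcal C=\bigoplus_kA_k\otimes F_{p+k}\mathcal D_B$. Then $\operatorname{gr}^F\mathcal C=L_eA$. The direct image theorem of Saito and Mochizuki, in the form recalled in [S, Section 2], gives strictness,
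$$\mathcal H^i(F_p\mathcal C)=F_p\mathcal P_i\subset\mathcal P_i=\mathcal H^i(\mathcal C),\tag{2.2}$$
together with a filtered decomposition of $\mathcal C$ and relative hard Lefschetz. Since $\mathcal P_i$ is holonomic, (P2) follows, with $N_i=\operatorname{gr}^F\mathcal P_i$.

All fibres have dimension $n$ [Ma1], so $A_k\in D^{\le k}$. Together with the duality $R\mathcal Hom(A_k,\omega_B[n])\cong A_{-k}$, this gives (P3).

## 3. The symmetry for a package

Fix a package. Put
$$A'=\operatorname{Kos}L_eA,\qquad \mathsf P_iA'=\operatorname{Kos}(\tau_{\le i}L_eA),\qquad\bar A=\bigoplus_i\operatorname{Kos}(N_i[-i]),$$
where $c$ has weight $-1$. These complexes are bounded in the degree $j$. The operators $v,\theta,\omega$ act on $A'$ and shift $\mathsf P$ by $-1,1,2$. They commute with the natural quasi-isomorphisms
$$A'\to A,\qquad\operatorname{gr}^{\mathsf P}A'\to\bar A.\tag{3.1}$$

Let $G_{i,k}$ be the weight $k$ part of the $i$th summand of $\bar A$. Put
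$$\bar A_k=\bigoplus_iG_{i,k},\qquad \bar A^{(s)}=\bigoplus_{i-k=s}G_{i,k}.$$
By (P2), $\bar A_k\cong A_k$ in $D(\mathcal O_Y)$.

Also by (P2), $\omega$ and the grading by $i$ extend to an $\mathfrak{sl}_2$-action on $\bar A$. Let $\Lambda$ be its lowering operator and $w'$ its Weil element. Since $v$ lowers $i$ by one and $(\operatorname{ad}\omega)^2v=0$, we have
$$[\Lambda,v]=0,\qquad[\Lambda,\theta]=v,\qquad w'v\,w'^{-1}=\theta.\tag{3.2}$$
The map $w'$ sends tridegree $(j,i,k)$ to $(j-2i,-i,k-i)$.

Call $j-2k$ the *shifted degree*. In it, $\delta,v,\theta$ have degree one and $\omega$ has degree zero. Each shifted degree contains only finitely many weights.

Below we apply $L_u$ to $A'$ and $\bar A$, using a new copy of $S$, and write $m$ for its polynomial degree. The maps (3.1) remain quasi-isomorphisms after such a twist whenever the filtration by polynomial degree is complete on each homogeneous piece. This applies to $\widehat L_u$ on small open sets. It also applies to $L_v$, since fixing $j-2k$ and $k+m$ leaves finitely many $m$.

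**Proposition 3.1.**

(a) *$L_v\bar A^{(s)}$ has cohomology only in shifted degree $s$.*

(b) *$L_\theta\bar A_k\cong N_k[-k]$ in the derived category of graded $S$-modules, where $G_{i,k}\otimes S^m$ has grading $i-m$.*

*Proof.* Filter $L_vA'$ by the complexes of $S$-modules $Q_s=\bigoplus_k\mathsf P_{s+k}A'_k\otimes S$. This filtration is finite in each shifted degree, and $\operatorname{gr}^Q_s\simeq L_v\bar A^{(s)}$.

*Step 1: its spectral sequence degenerates at $E_1$.* We adapt Deligne's Lefschetz argument [D], working on stalks. On $A'\otimes S[x,z]$ consider
$$D=d_{A'}+x\,v\cdot\xi+z\,\theta\cdot\xi,\qquad \ell=\omega-x\,\partial_z.$$
By (P1), $D^2=0$ and $[\ell,D]=0$. Grade this complex by $j+2\deg_x$, and filter it by $h=i+\deg_x-\deg_z$. Fixing the degree and $h$ leaves finitely many monomials in $x,z$. Hence
$$E_1=H(\bar A\otimes S[x,z],D).$$

By (3.2), the $\mathfrak{sl}_2$-triple $(\ell,h,\Lambda-z\partial_x)$ commutes with $D$ on $\bar A\otimes S[x,z]$. So $E_1$ is a locally finite $\mathfrak{sl}_2$-module.

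Suppose $E_r=E_1$. The differential $d_r$ commutes with $\ell$ and lowers $h$ by $r\ge1$. If $\alpha$ is primitive with $h=-b$, then $\ell^{b+1}d_r\alpha=0$. But $\ell^{b+r}$ is injective on the part with $h=-b-r$, so $d_r\alpha=0$. Hence $d_r=0$, and the spectral sequence degenerates.

Inverting $x$ is a filtered direct limit, so it preserves degeneration. After inverting $x$, the filtered automorphism $\exp(zx^{-1}\omega)$ conjugates $D$ to $d_{A'}+x\,v\cdot\xi$. The resulting complex has the filtered direct summand
$$\bigoplus_mA'\otimes S^mx^m\cong L_vA',$$
filtered by $i+m$. On each summand where $k+m$ is constant, this filtration is a shift of $Q$. This proves Step 1.

*Step 2: supports.* The map $w$ identifies $L_eA$, with its degree and weight, with $L_vA$, with its shifted degree and the grading $-(k+m)$. By Step 1, $\mathcal H(L_v\bar A)$ is the associated graded of a finite filtration on $\bigoplus N_i$. Its stalks are therefore finitely generated, with support of codimension at least $d$.

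The same is true for $L_\theta\bar A_k$, because of the isomorphism
$$w':L_v\bar A^{(s)}\xrightarrow{\ \sim\ }L_\theta\bar A_{-s}.\tag{3.3}$$
It sends shifted degree $g$ to degree $g-2s$.

*Step 3: concentration.* Let $R$ be the localization of the stalk $S_y$ at its maximal graded ideal, and let $Z$ be the corresponding localization of $L_\theta\bar A_k$. We have $Z\otimes^L_R\mathcal O_{Y,y}\cong\bar A_{k,y}$. By (P3), the minimal free resolution of $Z$ lies in degrees $[k-d,k]$.

Over a regular local ring, a free complex of length $d$ whose cohomology has support of codimension at least $d$ is exact except at its right end. This is the acyclicity lemma. A finitely generated graded $S_y$-module vanishes if its localization does. So $L_\theta\bar A_k$ has cohomology only in degree $k$, and (3.3) gives (a).

It now follows that $\mathcal H^s(L_v\bar A^{(s)})=\mathcal H^s(L_vA')\cong N_s$. Under (3.3), the weight $\kappa$ part of $N_s$ lands in grading $\kappa-s$. The isomorphism $w':N_s\to N_{-s}$ shifts weights in the same way. This gives (b). ∎

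**Proposition 3.2.** *Let $U$ be small.*

(a) *$\widehat L_\theta A_k(U)$ has cohomology only in degree $k$. Call it $C_k$.*

(b) *The maps $v\cdot\xi:C_k\to C_{k-1}$ and $e\cdot\xi:C_k\to C_{k+1}$ vanish.*

(c) *There is an $S$-linear isomorphism $C_k\cong\widehat N_k(U)$, natural in $U$, where $\widehat N_k$ is the product of the graded pieces of $N_k$.*

*Proof.* By Cartan's Theorem B, $H^i(L_eA(U))=N_i(U)$. Hence (3.1) and Proposition 3.1 hold for sections over $U$.

Let $Z=\widehat L_{v+\theta}A'(U)$, graded by shifted degree. It has two increasing filtrations by subcomplexes. The first, $W_k$, is the part of weight at most $k$ in $A'$. The second is
$$R_r=\prod_m\bigoplus_k\mathsf P_{r+2k+m}A'_k(U)\otimes S^m.$$
In each shifted degree, $W$ is finite, while $R$ is exhaustive and defines the $\xi$-adic topology.

The complex $\operatorname{gr}^W_kZ$ computes the cohomology of $\widehat L_\theta A_k(U)$. Moreover, $\operatorname{gr}^R\operatorname{gr}^W_kZ\simeq L_\theta\bar A_k(U)$ has cohomology only in shifted degree $-k$. By completeness, so does every $R_r\operatorname{gr}_k^WZ$. This proves (a). It also shows that $C_k=\varprojlim_r C_k/R_rC_k$, with graded pieces $H^{-k}(\operatorname{gr}^R_r\operatorname{gr}_k^WZ)$.

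For (b) we use three facts.

1. *$H^{-k}(R_rW_k)\to H^{-k}(R_r)$ is surjective.* Indeed, $R_r/R_rW_k$ has cohomology only in shifted degrees below $-k$.

2. *$H(R_r)\to H(\operatorname{gr}^R_r)$ is surjective.* The map $\exp\omega$ preserves $R$ and identifies $Z$ with $\widehat L_vA'(U)$. The latter is the product of its pieces with $k+m=\kappa$, and on such a piece $R_r=Q_{r+\kappa}$. The map $H(Q_s)\to H(\operatorname{gr}^Q_s)$ is surjective by Proposition 3.1(a).

3. *$H^{-k}(\operatorname{gr}^R_rW_k)$ maps isomorphically to both $H^{-k}(\operatorname{gr}^R_r)$ and $H^{-k}(\operatorname{gr}^R_r\operatorname{gr}^W_k)$.* We have $\operatorname{gr}^RZ\simeq L_{v+\theta}\bar A(U)$. By (3.2), $\exp\Lambda$ identifies this with $L_\theta\bar A(U)$. This identification preserves $W$ and is the identity on $\operatorname{gr}^W$. Now apply Proposition 3.1(b).

Together these show that $H^{-k}(R_rW_k)\to\operatorname{gr}^R_rC_k$ is surjective. Since $v\cdot\xi$ is the connecting map for $W$, we obtain
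$$R_rC_k\subset\ker(v\cdot\xi)+R_{r-1}C_k.$$
The image of $v\cdot\xi$ therefore lies in $\bigcap_rR_rC_{k-1}=0$. Conjugating by $w$, which commutes with $\theta$, gives $e\cdot\xi=0$.

By (a) and (b), the spectral sequence of $W$ gives $C_k\cong H^{-k}(Z)$. Using $\exp\omega$, $w$ and $w'$ in turn,
$$H^{-k}(Z)\cong H^{-k}(\widehat L_vA(U))\cong\widehat N_{-k}(U)\cong\widehat N_k(U).$$
All these maps are independent of coordinates. ∎

**Proof of Theorem B, given a package.** Part (a) follows from (2.1) and Proposition 3.1(b). For (b), Proposition 3.2 gives $E_Y$-linear maps of complexes of sheaves
$$A_k\to\operatorname{Kos}\widehat L_\theta A_k\leftarrow\operatorname{Kos}\tau_{\le k}\widehat L_\theta A_k\to\operatorname{Kos}\widehat N_k[-k]\leftarrow\operatorname{Kos}N_k[-k].$$
They are quasi-isomorphisms on every small open set. For the last one, note that $G_{k,i}$ is acyclic for $|i|>n$. ∎

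This settles the smooth setting. The package for the singular setting is constructed in Section 6.

In the smooth setting $P_{-n}$ is constant of rank one [S, Section 4]. So the case $k=-n$ of (b) gives Matsushita's theorem [Ma2] in the explicit form
$$\textstyle\bigwedge^q\theta:\Omega_B^q\xrightarrow{\ \sim\ }R^qf_*\mathcal O_M.\tag{3.4}$$

## 4. Proof of Theorem A

### 4.1. The deformation

Put $d_t=\bar\partial+t\partial$. For $\varphi\in A^{0,1}(M,T_M)[[t]]$, contraction $\iota_\varphi$ is an even derivation of type $(-1,1)$. Expanding the exponential gives
$$\exp(-\iota_\varphi)\,d_t\exp(\iota_\varphi)=t\partial+\bar\partial_\varphi+\mathcal N_\varphi,\tag{4.1}$$
where
$$\bar\partial_\varphi=\bar\partial+t[\partial,\iota_\varphi],\qquad\mathcal N_\varphi=[\bar\partial,\iota_\varphi]+\tfrac t2[[\partial,\iota_\varphi],\iota_\varphi].$$

The operator $\mathcal N_\varphi$ is contraction with a $T_M$-valued $(0,2)$-form. Its vanishing is the Maurer–Cartan equation for the Beltrami differential $t\varphi$. If it vanishes, we obtain a formal deformation $M_t$, and $(\mathcal A^{p,\bullet}[[t]],\bar\partial_\varphi)$ is a fine resolution of $\Omega^p_{M_t}$. The algebra automorphism $\exp(t\iota_\varphi)$ then intertwines $\partial+\bar\partial_\varphi$ with $\partial+\bar\partial$.

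**Lemma 4.1.** *There is a $\varphi$ with $\mathcal N_\varphi=0$ and $\iota_\varphi f^*\beta\equiv-\theta(\beta)\pmod t$ for every local holomorphic one-form $\beta$ on $B$.*

*Proof.* We construct a closed two-form of half rank, in the spirit of [KV]. For $u\in A^{0,1}(M)[[t]]$ and $\lambda\in A^2(B)[[t]]$, put
$$\Sigma=\sigma+\omega+d_tu+f^*\lambda.$$
We do not assume that $\lambda$ is closed.

The form $\Sigma^{2,0}=\sigma+f^*\lambda^{2,0}$ is nondegenerate. Indeed, modulo $t$, a vector in its kernel is $\sigma$-dual to a covector pulled back from $B$. It is therefore vertical, hence lies in the kernel of $\sigma$.

Define $\varphi$ by $\iota_\varphi\Sigma^{2,0}=\Sigma^{1,1}$. Then
$$\exp(-\iota_\varphi)\Sigma=\Sigma^{2,0}+\Psi$$
with $\Psi$ of type $(0,2)$. For every choice of $u$ and $\lambda$,
$$\iota_\varphi f^*\beta=\iota_\varphi v(\beta)\Sigma^{2,0}=v(\beta)\Sigma^{1,1}\equiv-\theta(\beta)\pmod t.$$

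Let $\pi_\varphi$ be $\exp(-\iota_\varphi)$ followed by projection to forms of type $(0,\bullet)$. Modulo $t$, the map $\pi_\varphi f^*$ is the algebra homomorphism
$$\vartheta:(A^\bullet(B),\bar\partial)\to(A^{0,\bullet}(M),\bar\partial),\qquad dy_a\mapsto\theta_a,\quad d\bar y_a\mapsto f^*d\bar y_a.$$
It is injective, since these $2n$ forms are independent wherever $f$ is submersive. By (3.4), it comes from a quasi-isomorphism of bounded complexes of fine sheaves on $B$. So its cokernel is acyclic.

Applying (4.1) to $\Sigma^{2,0}+\Psi$ and taking the $(0,3)$-part gives
$$\bar\partial_\varphi\Psi=\pi_\varphi f^*d_t\lambda.$$
Suppose $\Psi=t^r\Psi_r+O(t^{r+1})$ with $r\ge0$. Injectivity of $\vartheta$ gives $d_t\lambda=O(t^r)$, so $\bar\partial\Psi_r$ lies in the image of $\vartheta$. Since the cokernel is acyclic, we can write
$$\Psi_r=-\bar\partial u'-\vartheta(\lambda').$$

Replace $(u,\lambda)$ by $(u+t^ru',\lambda+t^r\lambda')$. Then $\varphi$ changes by some $\epsilon=O(t^r)$, and the new $\Psi$ is
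$$\Psi+\tfrac12\iota_\epsilon^2\Sigma^{2,0}+t^r\pi_{\varphi+\epsilon}(d_tu'+f^*\lambda')\equiv\tfrac12\iota_\epsilon^2\Sigma^{2,0}\pmod{t^{r+1}}.$$
For $r\ge1$ this is zero modulo $t^{r+1}$. For $r=0$ we have $\iota_\epsilon f^*\beta\equiv0\pmod t$ for all $\beta$. So, on the dense set where $f$ is submersive, $\epsilon$ modulo $t$ takes values in the vertical tangent spaces. These are isotropic, and the expression again vanishes modulo $t$.

Starting from $u=\lambda=0$, this process converges $t$-adically to a solution of $\Psi=0$. Then $\pi_\varphi f^*d_t\lambda=0$, so $d_t\lambda=0$ and $d_t\Sigma=0$. The $(1,2)$-part of (4.1), applied to $\Sigma^{2,0}$, now gives $\mathcal N_\varphi\Sigma^{2,0}=0$. By nondegeneracy, $\mathcal N_\varphi=0$. ∎

### 4.2. The Rees modules

Fix such a $\varphi$. Put
$$\widehat{\mathcal D}=\prod_mF_m\mathcal D_B\,t^m,\qquad\widehat{\mathcal P}_k=\prod_pF_p\mathcal P_k\,t^p,\qquad\mathbf L_k=\prod_mA_k\otimes F_m\mathcal D_B\,t^m.$$
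Locally $\mathbf L_k=A_k[[t,\xi]]$, where $\xi_a=t\,\partial/\partial y_a$.

The operators $\iota_\varphi$, $t\partial$ and $\bar\partial_\varphi$ induce right $\widehat{\mathcal D}$-linear operators on $\mathbf L=\bigoplus_k\mathbf L_k$. Modulo $t$, the operator $t\partial$ induces $e\cdot\xi$. By Lemma 4.1, $\bar\partial_\varphi$ induces $\bar\partial+\theta\cdot\xi$. We claim that
$$(\mathbf L_k,\bar\partial_\varphi)\cong\widehat{\mathcal P}_k[-k]\quad\text{in }D(\widehat{\mathcal D}).\tag{4.2}$$

Let $U$ be small. The complex $\mathbf L_k(U)$ is $t$-torsion-free and $t$-adically complete, with reduction $\widehat L_\theta A_k(U)$. By Proposition 3.2(a), it has a single cohomology module $\mathbf C_k$, in degree $k$. This module is $t$-torsion-free and $t$-adically separated, and $\mathbf C_k/t\mathbf C_k=C_k$.

By (4.1), the total complex $(\mathbf L,\bar\partial_\varphi+t\partial)$ is isomorphic to $(\mathbf L,d_t)$. Grouping terms by $p=m-k$ identifies the latter with $\prod_pF_p\mathcal C$. By (2.2), its $k$th cohomology on $U$ is $\widehat{\mathcal P}_k(U)$, which has no $t$-torsion.

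The spectral sequence of the finite filtration by $k$ therefore gives a complex
$$\cdots\to\mathbf C_k\xrightarrow{d_1}\mathbf C_{k+1}\to\cdots$$
with torsion-free cohomology $\widehat{\mathcal P}_k(U)$. By Proposition 3.2(b), $d_1\equiv0\pmod t$.

Write $d_1\alpha=t\alpha'$. Then $\alpha'$ is a cocycle whose class is killed by $t$, so it is a coboundary. Thus $\operatorname{im}d_1=t\operatorname{im}d_1$, and separatedness forces $d_1=0$. Hence $\mathbf C_k\cong\widehat{\mathcal P}_k(U)$, naturally in $U$. This proves (4.2).

Now apply the de Rham functor for $\widehat{\mathcal D}$-modules. Locally it is the Koszul complex of right multiplication by the $\xi_a$. It sends $\mathbf L_k$ to a resolution of $(A_k[[t]],\bar\partial_\varphi)\simeq Rf_*\Omega^{n+k}_{M_t}[n-k]$. It sends $\widehat{\mathcal P}_k$ to $\prod_pF_p\operatorname{DR}(\mathcal P_k)t^p$. This gives the first isomorphism of Theorem A.

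For $p\ge n$, the complex $F_p\operatorname{DR}(\mathcal P_k)$ has coherent terms and represents $P_k\otimes\mathbb C$. For $p<-n$ it is zero. So after inverting $t$, the product may be replaced by $F_n\operatorname{DR}(\mathcal P_k)[[t]]$, as one sees on small open sets.

On all sufficiently small balls $U$ around $b\in B$, the latter has cohomology $H^*(U,P_k\otimes\mathbb C)[[t]]$. By constructibility this is $\mathcal H^*(P_k)_b\otimes\mathbb C[[t]]$. Hence the natural map
$$F_n\operatorname{DR}(\mathcal P_k)\otimes_{\mathbb C}\mathbb C[[t]]\to F_n\operatorname{DR}(\mathcal P_k)[[t]]$$
is a quasi-isomorphism. This gives the second isomorphism. ∎

## 5. Proof of Theorem C

Put $K=Rf_*\mathbb Q_M$ and $K_{\le q}={}^p\tau_{\le n+q}K$. We show that this filtration is multiplicative, and that the Hodge filtration of $M_t$ is a multiplicative filtration opposite to it.

### 5.1. The perverse filtration

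**Proposition 5.1.** *With complex coefficients, the cup product $K_{\le p}\otimes K_{\le q}\to K$ factors through $K_{\le p+q}$.*

*Proof.* We use the Weil model, in Kalkman's form [Kal], for the commuting Hamiltonian vector fields of the functions $f^*y_a$.

*Step 1: the model.* On a chart of $B$, put
$$\mathcal W=f_*\mathcal A^{\bullet,\bullet}\otimes\textstyle\bigwedge(c_1,\dots,c_n)\otimes\mathbb C[\eta_1,\dots,\eta_n],\qquad dc_a=\eta_a.$$
Give $c_a$ type $(0,1)$ and $\eta_a$ type $(1,1)$. The $c_a$ transform as a frame of $T_B$, say $c'=gc$, and then $\eta'=g\eta+(dg)c$. This defines a global sheaf of bigraded algebras. The inclusion $f_*\mathcal A\to(\mathcal W,d)$ is a quasi-isomorphism of dg algebras. It remains a quasi-isomorphism after passing to induced $\mathcal D$-modules.

The derivation $I=c\cdot v$ is globally defined, because $v$ kills $dg$. Put $\mathcal L_a=[d,v_a]$. The vector fields commute, so $[I,[d,I]]=0$. Hence $\exp(-I)\,d\exp(I)=D_0+D_1$, where
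$$D_0=\bar\partial+v\cdot\eta-c\cdot\mathcal L,\qquad D_1=\partial+\eta\cdot\partial_c.$$
These derivations have types $(0,1)$ and $(1,0)$, and $D_0$ is $\mathcal O_B$-linear. From now on $\mathcal W$ carries the differential $D_0+D_1$.

Let $\mathcal W_{\le q}$ be the canonical truncation with respect to $D_0$. These subcomplexes satisfy $\mathcal W_{\le p}\mathcal W_{\le q}\subset\mathcal W_{\le p+q}$. The $q$th graded piece is quasi-isomorphic to $\mathcal E_q[-q]$, where
$$\mathcal E_q^\kappa=\mathcal H^q(\mathcal W^{\kappa,\bullet},D_0),$$
with differential $D_1$.

It suffices to prove that the induced complex $\widetilde{\mathcal E}_q$ has cohomology only in degree $\kappa=n$. Indeed, the filtration is finite in each degree, so this gives $\widetilde{\mathcal W}_{\le q}\cong\tau_{\le n+q}\widetilde{\mathcal W}$. Since $\widetilde{\mathcal W}\simeq\mathcal C[-2n]$, applying $\operatorname{DR}$ identifies $\mathcal W_{\le q}\to\mathcal W$ with the complexification of $K_{\le q}\to K$. The remaining assertion is local, so we fix coordinates.

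*Step 2: the $D_0$-cohomology.* Filter $(\mathcal W,D_0)$ decreasingly by the degree $r$ in $c$. We claim that the spectral sequence degenerates at $E_1=\mathcal H(L_vA)\otimes\bigwedge(c)$.

The operators $\mathcal L_a$ preserve types and commute with $\sigma\wedge$, so they commute with $w$. Thus $w^{-1}$ identifies our complex, up to regrading, with $\operatorname{gr}^F$ of
$$\mathcal C'=\big(\mathcal C\otimes\textstyle\bigwedge(c),\ d_{\mathcal C}-c\cdot\mathcal L\big).$$
The automorphism $\exp(c\cdot v)$ preserves the filtration by $r$ and conjugates this differential to $d_{\mathcal C}$. So the spectral sequence of $\mathcal C'$ degenerates at $E_1$.

By (2.2), the $E_1$-page of $F_p\mathcal C'$ injects into that of $\mathcal C'$ and surjects onto that of $\operatorname{gr}^F_p\mathcal C'$. By induction on the page, both of these spectral sequences degenerate as well. This proves the claim.

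*Step 3: the $D_1$-cohomology.* The differential of $\bigoplus_q\widetilde{\mathcal E}_q$ is $D_1+e\cdot\partial_y$. Filter this complex decreasingly by $\kappa+r-m$, where $m$ is the order in $\partial_y$. In each degree this filtration is exhaustive and eventually zero. By Step 2, the associated graded complex is
$$\big(\mathcal H(L_vA)\otimes\textstyle\bigwedge(c)\otimes S,\ \ \eta\cdot\partial_c+e\cdot\xi\big).$$
Since $w^{-1}ew=-v$, the map $w^{-1}$ identifies it with $L_v\bar A$, with the sign of the differential reversed.

It remains to compare degrees. Take a class in $N_i$ of weight $k_0$, multiplied by a monomial of degree $r$ in $c$. In $\bar A$ it has degree $j=i-r$ and weight $k=k_0-r$. Its image under $w$ has $\kappa=n-k_0$. By Proposition 3.1(a), cohomology occurs only when $j-2k=i-k$. This says $k_0=0$, that is, $\kappa=n$. ∎

### 5.2. The opposite filtration

Let $\mathbb K=\mathbb C((t))$. By the constructibility argument at the end of Section 4, $(f_*\mathcal A[[t]][t^{-1}],d)$ represents $K\otimes\mathbb K$ with its cup product. The subcomplexes
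$$F^p=\exp(t\iota_\varphi)\,f_*\mathcal A^{\ge p,\bullet}[[t]][t^{-1}]$$
satisfy $F^pF^q\subset F^{p+q}$. By Theorem A,
$$\operatorname{gr}_F^p\cong(P_{p-n}\otimes\mathbb K)[-n-p].$$

The connecting maps thus form a complex of perverse sheaves whose $p$th term and $p$th cohomology are both isomorphic to $P_{p-n}\otimes\mathbb K$. Perverse sheaves have locally finite length, so these maps vanish.

Put $K'_p={}^p\tau_{\le n+p}F^p$. Checking on perverse cohomology, the natural maps give isomorphisms
$$\bigoplus_pK'_p\cong K\otimes\mathbb K,\qquad\bigoplus_{p\ge q}K'_p\cong F^q,\qquad\bigoplus_{p\le q}K'_p\cong K_{\le q}\otimes\mathbb K.$$
The product on $K'_p\otimes K'_q$ factors through $F^{p+q}$. By Proposition 5.1, it also factors through $K_{\le p+q}\otimes\mathbb K$. So its only nonzero component lies in $K'_{p+q}$.

### 5.3. Descent to $\mathbb Q$

Let $h'$ act on $K'_p$ by the scalar $p$. It is a derivation of the cup product. Choose a $\mathbb Q$-linear map $\rho:\mathbb K\to\mathbb Q$ with $\rho(1)=1$, and let $h$ be the composite
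$$K\to K\otimes\mathbb K\xrightarrow{h'}K\otimes\mathbb K\xrightarrow{1\otimes\rho}K.$$
The cup product $\mu$ is defined over $\mathbb Q$, and the derivation identity is linear in $h'$. Hence $h\mu=\mu(h\otimes1+1\otimes h)$.

Choose any rational decomposition $K\cong\bigoplus_pP_{p-n}[-n-p]$. In it, the matrix of $h'$ is triangular with diagonal entries $p\cdot\mathrm{id}$, and therefore so is that of $h$. These scalars are distinct, so a unipotent change of decomposition makes $h$ diagonal. Call the new summands $K_p$.

The component $\mu_{p,q}^r:K_p\otimes K_q\to K_r$ satisfies $(r-p-q)\mu^r_{p,q}=0$. This proves Theorem C. ∎

## 6. Singular symplectic varieties

We now construct a package in the singular setting. Embed $X$ as a closed subvariety of $Z=Y\times\mathbb P^N$.

By Kaledin [Ka, Theorem 2.3], $X$ has a finite stratification by smooth symplectic leaves. Let $X_c$ be the union of the leaves of codimension $2c$. Near $x\in X_c$ there is an analytic product decomposition [KS, Appendix]
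$$(X,x)\cong(X_c,x)\times(X',x'),\qquad\sigma=\sigma_c+\sigma',\tag{6.1}$$
compatible with the strata, where $X'$ is a symplectic germ of dimension $2c$.

We use three standard consequences of Saito's theory [Sa1], which also hold for $X'$.

- $I\Omega^p\in D^{\le2n-p}$.
- $R\mathcal Hom(I\Omega^p,\omega_Z[\dim Z])\cong I\Omega^{2n-p}[2n]$.
- $I\Omega^p$ is a direct summand of $R\nu_*\Omega^p_{\widetilde X}$ for a projective resolution $\nu:\widetilde X\to X$.

Local cohomology of $\mathcal O_Z$ along a submanifold vanishes below its codimension. Dualizing a free resolution therefore gives the following implication near any point of $X_c$:
$$I\Omega^{2n-p}\in D^{\le b}\quad\Longrightarrow\quad R\Gamma_{X_c}I\Omega^p\in D^{\ge2c-b}.\tag{6.2}$$

Let $Z_c=Z\setminus\bigcup_{c'>c}X_{c'}$, with inclusions $j_c:Z_{c-1}\to Z_c$. Define the Deligne-type functor
$$J=\tau_{\le n-1}Rj_{n*}\cdots\tau_{\le0}Rj_{1*}.$$

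**Theorem 6.1.** *If $x\in X_c$ and $c\ge1$, then $\mathcal H^q(I\Omega_X^p)_x=0$ for all $p$ and all $q\ge c$. Moreover, $I\Omega^p_X\cong J(\Omega^p_{X_{\rm reg}})$. In particular, $\sigma^k$ induces an isomorphism $I\Omega_X^{n-k}\cong I\Omega_X^{n+k}$.*

Xin [X] introduced this support condition, showed that it implies the last isomorphism, and proved it when symplectic resolutions exist locally. His introduction remarks that the condition can fail without such a resolution. The theorem shows that it cannot fail on a symplectic variety.

*Proof.* Suppose the vanishing holds on $Z_c$. Then (6.2) puts $R\Gamma_{X_c}I\Omega^p$ in degrees at least $c+1$. So restriction gives a natural isomorphism
$$I\Omega^p|_{Z_c}\cong\tau_{\le c-1}Rj_{c*}(I\Omega^p|_{Z_{c-1}}).\tag{6.3}$$
It therefore suffices to prove the vanishing. We use induction on $c$.

Under (6.1), $I\Omega_X^p$ is the direct sum of the complexes $\Omega^{p-b}_{X_c}\boxtimes I\Omega^b_{X'}$. So we may replace $X$ by $X'$. Thus $c=n$, $X_n=\{x\}$, and the vanishing holds away from $x$.

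For $k\ge1$, consider
$$s:I\Omega^{n-k}\to R\nu_*\Omega_{\widetilde X}^{n-k}\xrightarrow{\sigma^k}R\nu_*\Omega_{\widetilde X}^{n+k}\to I\Omega^{n+k}.$$
This is an isomorphism on $X_{\rm reg}$. By (6.3), it is an isomorphism away from $x$.

By (6.2), $H^q_x(I\Omega^{n-k})=0$ for $q<n+k$. For such $q$, the stalk $\mathcal H^q(I\Omega^{n-k})_x$ injects into $(R^qj_{n*}j_n^*I\Omega^{n-k})_x$. Hence $s$ is injective on this stalk. Since $I\Omega^{n+k}\in D^{\le n-k}$, we get
$$\mathcal H^q(I\Omega^{n-k})_x=0\qquad(n-k<q<n+k).\tag{6.4}$$

Now use the spectral sequence of the Hodge filtration,
$$E_1^{p,q}=\mathcal H^q(I\Omega^p)_x\ \Longrightarrow\ \mathcal H^{p+q-2n}(\mathrm{IC}_X\otimes\mathbb C)_x.$$
Its terms vanish for $p+q>2n$. By (6.4), they also vanish when $p+q=2n-1$ and $p<n$. So for $p\le n$, the term $E_1^{p,2n-p}$ neither receives nor emits a nonzero differential. Since $\mathcal H^0(\mathrm{IC}_X)_x=0$, this term is zero.

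Together with (6.4) and the bound $I\Omega^p\in D^{\le 2n-p}$, this gives the vanishing for all $q\ge n$. ∎

**Lemma 6.2.** *Every fibre of $f|_{X_c}$ has dimension at most $n-c$. Consequently $Rf_*I\Omega^p_X\in D^{\le n}$.*

*Proof.* We follow Matsushita's argument [Ma1]. Take a projective resolution $\nu$ that is an isomorphism over $X_{\rm reg}$, and put $g=f\nu$. Symplectic varieties have rational singularities and trivial canonical sheaf. So $R^2g_*\mathcal O_{\widetilde X}\cong R^2g_*\omega_{\widetilde X}$, which is torsion-free on $f(X)$ by [Ko, Theorem 2.1].

The section defined by $\bar\sigma$ vanishes generically, hence everywhere. By Hodge theory, $\sigma$ vanishes on a resolution of every subvariety of a fibre of $g$. It therefore pulls back to zero under every holomorphic map from a connected manifold into a fibre: apply the previous sentence to the Zariski closure of the image.

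Let $V$ be a small connected submanifold of $X_c\cap f^{-1}(y)$. If $c=0$, we have just shown that $V$ is isotropic. Otherwise use (6.1), and choose a disc $\Delta\to X'$ sending $0$ to $x'$ and $\Delta\setminus\{0\}$ into $X'_{\rm reg}$.

The map $V\times\Delta\to X$ lifts to $\widetilde X$ outside a subset of codimension at least two. In particular, it lifts near a general point of $V\times\{0\}$. The pullback of $\sigma$ under this lift is the pullback of $\sigma_c|_V$. Restricting to $V\times\{0\}$ shows that $\sigma_c|_V=0$. Thus $\dim V\le n-c$.

By Theorem 6.1, the support of $\mathcal H^q(I\Omega^p)$ has fibres of dimension at most $n-q$ over $Y$. The second assertion follows. ∎

**End of the proof of Theorem B.** Compute $J$ using Godement resolutions. It is then an additive functor on complexes, compatible with restriction to open sets. Put
$$\mathcal I=J\Big(\bigoplus_p\Omega^p_{X_{\rm reg}}\Big).$$
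Multiplication by holomorphic forms on $Z$, the contractions $v(\beta)$, and the Weil element $w$ of $\sigma$ all act on $\bigoplus_p\Omega^p_{X_{\rm reg}}$. By functoriality they act on the bounded complex $\mathcal I$, and they satisfy the same relations exactly.

The maps in (6.3) come from truncation and restriction, so they are linear over $\bigoplus_p\Omega_Z^p$. Hence $\mathcal I$ and $\bigoplus_pI\Omega^p_X$ are quasi-isomorphic as complexes of graded modules over this algebra.

Let $\operatorname{pr}:Z\to Y$ be the projection, and put
$$A=\operatorname{pr}_*(\mathcal A_Z^{0,\bullet}\otimes_{\mathcal O_Z}\mathcal I).$$
Smooth functions are flat over holomorphic functions, by Malgrange's theorem. So the tensor product is a fine resolution of $\mathcal I$. Grade $A$ so that $A_k\simeq Rf_*I\Omega^{n+k}_X[n-k]$.

Let $e(\beta)$ act by $\operatorname{pr}^*\beta$, and let $\omega$ act by the Fubini–Study form. Then $\theta(\beta)=[\omega,v(\beta)]$ is multiplication by a $\bar\partial$-closed section of $\mathcal A^{0,1}_Z\otimes\mathcal O_X$. The relations in (P1) follow as in the smooth setting.

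By the module quasi-isomorphism above, $L_eA$ computes the associated graded of the filtered direct image of $\mathrm{IC}_X(n)$, and $\omega$ induces the Lefschetz operator. Saito's projective direct image theorem [Sa1, Théorème 5.3.1] gives strictness, hard Lefschetz and the resulting decomposition. This is (P2), with $N_i=\operatorname{gr}^F\mathcal P_i$.

Lemma 6.2 gives $A_k\in D^{\le k}$. The duality $R\mathcal Hom(A_k,\omega_Y[d])\cong A_{-k}$ then gives (P3). So $A$ is a package, and Section 3 applies. ∎

**Corollary 6.3.** *If $X$ and $Y$ are projective, then $\dim H^j(Y,P_k)=\dim IH^{n+k,n+j}(X)$ for all $j$ and $k$.*

*Proof.* Take hypercohomology in Theorem B(b), and use the degeneration of the Hodge spectral sequences of $P_k$ and $\mathrm{IC}_X$. ∎

## References

- [D] P. Deligne, *Théorème de Lefschetz et critères de dégénérescence de suites spectrales*, Publ. Math. IHÉS 35 (1968).
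- [DQ] *Multiplicative decomposition theorem via deformation quantizations*, arXiv:2612.10076.
- [FSY] C. Felisetti, J. Shen, Q. Yin, *On intersection cohomology and Lagrangian fibrations of irreducible symplectic varieties*, Trans. Amer. Math. Soc. 375 (2022).
- [Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. reine angew. Math. 600 (2006).
- [Kal] J. Kalkman, *BRST model for equivariant cohomology and representatives for the equivariant Thom class*, Comm. Math. Phys. 153 (1993).
- [Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).
- [KS] D. Kaplan, T. Schedler, *Crepant resolutions of stratified varieties via gluing*, preprint (2023).
- [KV] N. Kurnosov, M. Verbitsky, *Deformations and BBF form on non-Kähler holomorphically symplectic manifolds*, preprint (2019).
- [Ma1] D. Matsushita, *Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds*, Math. Res. Lett. 7 (2000).
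- [Ma2] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005).
- [MSY1] D. Maulik, J. Shen, Q. Yin, *Fourier–Mukai transforms and the decomposition theorem for integrable systems*, arXiv:2301.05825.
- [MSY2] D. Maulik, J. Shen, Q. Yin, *Perverse filtrations and Fourier transforms*, arXiv:2308.13160.
- [MSY3] D. Maulik, J. Shen, Q. Yin, *Dualizable abelian fibrations*, arXiv:2602.19318.
- [S] C. Schnell, *Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds*, arXiv:2303.05364.
- [Sa1] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).
- [Sa2] M. Saito, *Induced D-modules and differential complexes*, Bull. Soc. Math. France 117 (1989).
- [SY1] J. Shen, Q. Yin, *Topology of Lagrangian fibrations and Hodge theory of hyper-Kähler manifolds*, Duke Math. J. 171 (2022).
- [SY2] J. Shen, Q. Yin, *Perverse-Hodge complexes for Lagrangian fibrations*, arXiv:2201.11283.
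- [T] B. Tighe, *The LLV algebra for primitive symplectic varieties with isolated singularities*, arXiv:2211.06776.
- [WWY] B. Wang, S. Wang, C. Yu, *Compatibility of perverse truncation of Ngô fibrations*, arXiv:2610.39945.
- [X] Z. Xin, *Perverse-Hodge complexes for Lagrangian fibrations and symplectic resolutions*, arXiv:2503.14890.
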